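\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools,enumerate}
\usepackage{hyperref}

\newcommand\bF{\mathbb{F}}
\newcommand\bZ{\mathbb{Z}}
\newcommand\bK{\mathbb{K}}
\newcommand\bG{\mathbf{G}}
\newcommand\OO{\mathcal{O}}
\newcommand\PP{\mathcal{P}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fb{\mathfrak{b}}
\newcommand\fc{\mathfrak{c}}
\newcommand\fg{\mathfrak{g}}
\newcommand\fz{\mathfrak{z}}
\newcommand\GL{\operatorname{GL}}
\newcommand\SL{\operatorname{SL}}
\newcommand\End{\operatorname{End}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\gap{\operatorname{gap}}
\newcommand\EE{\operatorname{\mathbb{E}}}
\newcommand\sse{\subseteq}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{que}[thm]{Question}
\newtheorem*{claim*}{Claim}
\newtheorem*{maincon}{Super-approximation Conjecture}
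\theoremstyle{remark}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}
\title[Super-approximation over function fields]{Super-approximation for arbitrary linear groups over global function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Expander graphs, thin groups, perfect groups, positive characteristic}
\subjclass[2020]{Primary: 20G30, 05C48; Secondary: 20H05, 11B30}

\begin{abstract}
Let $R$ be a finitely generated integral domain of Krull dimension one and characteristic $p>3$, and let $\Gamma\le\GL_d(R)$ be finitely generated. We prove that the congruence quotients of $\Gamma$, modulo all nonzero ideals of $R$, have a uniform spectral gap if and only if the identity component of the Zariski closure of $\Gamma$ is perfect. This settles the super-approximation conjectures of Lubotzky and of Longo and Salehi Golsefidy for these rings. Nothing is assumed about the unipotent radical, the trace field or the moduli. In characteristics two and three, we obtain the spectral gap for moduli whose prime factors have bounded multiplicity.
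\end{abstract}

\maketitle

\section{Introduction}
Let $R$ be a finitely generated integral domain, and let $\Gamma\le\GL_d(R)$ be generated by a finite symmetric set $\Omega$ containing the identity. We write
\[\mu=\frac12\delta_1+\frac1{2|\Omega|}\sum_{s\in\Omega}\delta_s.\]
For a finite quotient $Q$ of $\Gamma$, let $1-\gap(Q)$ be the norm of right convolution by $\mu$ on the functions of mean zero on $Q$. We say that $\Gamma$ has \emph{super-approximation} if $\gap(\Gamma\bmod\fa)$ is bounded away from zero as $\fa$ ranges over the ideals of finite index in $R$. Equivalently, the Cayley graphs of the congruence quotients are expanders.

Our subject is the following conjecture.
\begin{maincon}
Let $\overline\Gamma$ be the closure of $\Gamma$ in $\GL_d(\widehat R)$, where $\widehat R$ is the profinite completion of $R$. Then $\Gamma$ has super-approximation if and only if every open subgroup of $\overline\Gamma$ has finite abelianization.
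\end{maincon}

This formulation is due to Longo and Salehi Golsefidy~\cite{LSG}. It amends a conjecture of Lubotzky~\cite[Conjecture 2.25]{Lub}, in which the condition is that the Zariski closure of $\Gamma$ have perfect identity component. Lubotzky's version fails over $\bZ[i]$; see~\cite[Example 5]{SGV}.

\subsection{Main results}
We prove both versions in dimension one and characteristic greater than three.

\begin{thm}\label{t:main}
Let $R$ be a finitely generated integral domain of Krull dimension one and characteristic $p>3$. For a finitely generated group $\Gamma\le\GL_d(R)$ with Zariski closure $\bG$, the following are equivalent.
\begin{enumerate}
\item The group $\Gamma$ has super-approximation.
\item Every open subgroup of $\overline\Gamma$ has finite abelianization.
\item The identity component $\bG^\circ$ is perfect.
\end{enumerate}
\end{thm}

So, over these rings super-approximation depends only on the Zariski closure. When it holds, the translation action of $\Gamma$ on $\overline\Gamma$ has a spectral gap, and each congruence quotient $Q$ has diameter $O(\log|Q|)$.

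\begin{exmp}
Let $R=\bF_p[t]$. The theorem applies to every finitely generated subgroup of $\SL_m(R)\ltimes R^m$ that is Zariski dense in the special affine group. It also applies to the group generated by the block matrices
\[\begin{pmatrix} s&ds/dt\\0&s\end{pmatrix},\]
where $s$ ranges over a finite generating set of a Zariski dense subgroup of $\SL_m(R)$. In both cases, the modulus may be any nonzero polynomial.
\end{exmp}

The restriction on $p$ is needed only for high powers of primes.

\begin{thm}\label{t:bounded}
Let $\OO$ be a ring of $S$--integers in a global function field of any characteristic. Let $\Gamma\le\GL_d(\OO)$ be a finitely generated group whose Zariski closure has perfect identity component, and let $M\ge1$. Then $\gap(\Gamma\bmod\fa)$ is bounded away from zero as $\fa$ ranges over the nonzero ideals whose prime factors all have multiplicity at most $M$.
\end{thm}

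We do not treat rings of higher dimension, and we leave the following open.
\begin{que}
Does Theorem~\ref{t:main} hold for $p=2$ and $p=3$?
\end{que}

\subsection{Notes and references}
In characteristic zero, expansion for general Zariski dense subgroups goes back to Bourgain--Gamburd~\cite{BG}. It was extended to square-free moduli by Varj\'u~\cite{Var}, and to perfect groups and square-free moduli by Salehi Golsefidy--Varj\'u~\cite{SGV}. Arbitrary moduli were treated by Bourgain--Varj\'u~\cite{BV} for $\SL_d$, and by He--de Saxc\'e~\cite{HdS} for simple groups.

In positive characteristic, Bradford~\cite{Bra} considered subgroups of $\SL_2(\bF_p[t])$ and moduli whose irreducible factors have prime degree. Longo and Salehi Golsefidy~\cite{LSG} allow $\bG$ to be any simply connected, absolutely almost simple group, with $p>5$ and adjoint trace field $\bF_p(t)$. Their moduli are square-free, and the degrees of the irreducible factors must be distinct and free of small prime divisors. Becker and Breuillard~\cite{BB} note that their method covers prime ideals of prime degree, as well as most prime ideals. They record the extension of~\cite{SGV} to positive characteristic as an open problem. The case $M=1$ of Theorem~\ref{t:bounded} is such an extension.

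Our two deep inputs are Pink's strong approximation theorem~\cite{Pink} and the product theorem of Breuillard--Green--Tao~\cite{BGT} and Pyber--Szab\'o~\cite{PS}. Several techniques are borrowed as well. Regular subsets of product groups are used as in~\cite{Var}, and congruence layers are filled by commutators as in~\cite{BV}. Section~\ref{s:approx} combines an argument of Arora--Barak--Steurer~\cite{ABS} with an iterated intersection of translates, in the spirit of Sanders~\cite{San}. The use of quotient sets in Section~\ref{s:sums} goes back to Bourgain--Katz--Tao~\cite{BKT}. The closest predecessors of Section~\ref{s:ext} are the theorems of Lindenstrauss--Varj\'u~\cite{LV} and of Salehi Golsefidy--Srinivas~\cite{SGS}, which lift spectral gaps through group extensions.

\subsection{General strategy and intuition}
If the spectral gap fails, then the random walk lingers on an approximate subgroup. The usual next step is to show that the walk escapes from every large subgroup. In positive characteristic this is difficult, because subfields, field isomorphisms and derivations all give rise to subgroups.

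We avoid that step by producing an approximate subgroup which \emph{contains $\Omega$}. Such a set lies in no proper subgroup, and so subgroups never have to be classified. Together with the product theorem, this handles semisimple groups modulo square-free ideals.

The second ingredient is a sum--product estimate. If a set of short words is exponentially large, then boundedly many sums and products of these words nearly fill the ring spanned by $\Gamma$. We use this twice. First, it lets the spectral gap pass through any abelian extension whose kernel comes from a fixed linear representation, whether or not the extension splits. This accounts for the unipotent radical and for bounded powers of primes. Second, it nearly fills one congruence layer, from which commutators reach high powers of primes.

\section{Notation and terminology}
A nontrivial finite quotient of $\Gamma$ always has a positive gap. Whether the gap is uniform over a family of quotients does not depend on $\Omega$, and is unaffected by passing to a finite index subgroup of $\Gamma$ and its images. We use these standard facts freely. Implied constants may depend on $\Gamma$ and $\Omega$.

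Degrees of divisors and ideals are taken over $\bF_p$, so that $|\OO/\fa|=p^{\deg\fa}$. The \emph{height} $h(x)$ of an element of a global function field is the degree of its divisor of poles. If $0\ne x\in\fa$, then $\deg\fa\le h(x)$. The entries of a word of length $D$ in $\Omega$ have height $O(D)$. We write $L(E)$ for the Riemann--Roch space of a divisor $E$.

For a subset $A$ of a group, $A^r$ is the set of products of $r$ elements of $A$. For a finite group $H$, we let $m(H)$ be the least dimension of a nontrivial irreducible complex representation. We will quote the following results. In the first two, $G$ is a simply connected, absolutely almost simple group of bounded rank over a sufficiently large finite field $k$.
\begin{enumerate}[(F1)]
\item We have $m(G(k))\ge|k|^{1/2}$~\cite{LS}.
\item If $A$ generates $G(k)$ and $|A^3|\le T|A|$, then either $|A|$ or $|G(k)|/|A|$ is at most $(2T)^{O(1)}$~\cite{BGT,PS}.
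\item If $U,V,W\sse H$ and $|U||V||W|>|H|^3/m(H)$, then $UVW=H$~\cite{Gow}.
\item Let $f$ be a map between finite groups such that $f(xy)=f(x)f(y)$ for at least $99\%$ of all pairs $(x,y)$. Then $f$ agrees with a homomorphism on at least $98\%$ of its domain~\cite{BCLR}.
\item A finitely generated semiprime algebra of Gelfand--Kirillov dimension one is a finite module over its center, and the center is finitely generated~\cite{SSW}.
\item Let $\rho$ be a linear representation of $\Gamma$ such that $\rho(\Gamma)$ is not virtually solvable. By the theorems of Tits and Kesten, there is $c>0$ such that every fiber of $\rho$ has $\mu^{*D}$--measure at most $e^{-cD}$.
\end{enumerate}

\begin{defn}
A nonempty set $B\sse H_1\times\cdots\times H_l$ is \emph{regular}, with \emph{branching numbers} $N_1,\ldots,N_l$, if each prefix $(x_1,\ldots,x_{i-1})$ of an element of $B$ has exactly $N_i$ continuations $x_i$. The set of these continuations is a \emph{fiber} of $B$ at $i$.
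\end{defn}

\begin{lem}[cf.~\cite{Var}]\label{l:regular}
Every nonempty $A\sse\prod_i H_i$ has a regular subset $B$ with
\[|B|\ge|A|\Big/\prod_i(2+2\log_2|H_i|).\]
If $I=\{i\mid N_i>|H_i|\,m(H_i)^{-1/3}\}$, then $B^3$ projects onto $\prod_{i\in I}H_i$.
\end{lem}
\begin{proof}
Work backwards from the last coordinate. At each step, keep the most popular dyadic range of fiber sizes, and trim those fibers to a common size. For the second assertion, build three elements of $B$ one coordinate at a time, applying (F3) to their fibers whenever $i\in I$.
\end{proof}

\section{Approximate subgroups containing the generators}\label{s:approx}

\begin{lem}[cf.~\cite{Tao}]\label{l:sym}
Let $F$ be a nonempty finite subset of a group with $|FF^{-1}|\le T|F|$, and let $T'\ge2T$. Then the symmetric set $A=\{g : |F\cap Fg|\ge|F|/T'\}$ satisfies
\[|A|\ge|F|/2T,\qquad |A^r|\le (T')^rT^{r+1}|F|.\]
\end{lem}
\begin{proof}
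We have $\sum_g|F\cap Fg|=|F|^2$. The sum $\sum_g|F\cap Fg|^2$ counts the solutions of $x'x^{-1}=y'y^{-1}$ in $F$, and so is at least $|F|^3/T$. Elements outside $A$ contribute at most $|F|^3/2T$, which gives the first bound.

Fix $x\in F$, and fix an expression $g=g_1\cdots g_r$ for each $g\in A^r$. There are at least $|F|/T'$ ways to write $g_i=u_i^{-1}v_i$ with $u_i,v_i\in F$. The tuple
\[(xu_1^{-1},v_1u_2^{-1},\ldots,v_rx^{-1})\]
has its $r+1$ entries in $FF^{-1}$. It determines $g$, and then all of the $u_i$ and $v_i$. This gives the second bound.
\end{proof}

\begin{prop}\label{p:approx}
Let $c>0$. Consider a sequence of finite quotients $Q$ of $\Gamma$ and numbers $n\to\infty$ with $\log|Q|=O(n)$. Suppose that convolution by $\mu$ on $\ell^2(Q)$ has an eigenvalue $1-o(1)$ of multiplicity at least $e^{cn}$. Then there are symmetric sets $A\sse Q$ such that, for large $n$:
\begin{enumerate}[{\rm({A}1)}]
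\item $A$ contains the image of $\Omega$;
\item $|A^r|\le e^{o(n)}|A|$ for each fixed $r$;
\item $\mu^{*D}(A)\ge e^{-o(n)}$ whenever $D=O(n)$;
\item $|A|\le e^{-cn/2}|Q|$.
\end{enumerate}
\end{prop}
\begin{proof}
Write $\partial F=\sum_{s\in\Omega}|F\setminus Fs|$. We first find a small set with small boundary. Let $1-\varepsilon$ be the eigenvalue, and put $\ell=\lceil n/\sqrt\varepsilon\rceil$. Taking traces, we have
\[1\ge\|\mu^{*j}\|_2^2\ge e^{cn-o(n)}/|Q|\qquad(j\le\ell).\]
So, some $f=\mu^{*j}$ with $j<\ell$ satisfies $\|f*\mu\|_2\ge(1-o(1))\|f\|_2$. The Dirichlet energy of $f$ is then $o(\|f\|_2^2)$. The function $(f-\|f\|_2^2/4)_+$ has no more energy than $f$. Its squared norm is at least $\|f\|_2^2/2$, and its support has size at most $4/\|f\|_2^2$. By Cheeger's inequality, it has a nonempty level set $F$ with
\[|F|\le e^{-cn+o(n)}|Q|,\qquad \partial F=o(|F|).\]

We next arrange for small doubling. Let $\tau\to0$ slowly, and put $T=e^{\tau n}$. Note that
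\[\sum_{h\in Q}|F\cap hF|=|F|^2,\qquad\sum_{h\in Q}\partial(F\cap hF)\le2|F|\,\partial F.\]
Suppose the terms with $|F\cap hF|\le|F|/T$ contribute at least $\tau|F|^2$ to the first sum. Then one of these intersections is nonempty and has boundary ratio at most $(2/\tau)\,\partial F/|F|$. Replace $F$ by that intersection, and repeat. The process stops after $O(1/\tau)$ steps. If $\tau$ decays slowly enough, we still have $\partial F=o(|F|)$.

Now the set $E=\{h : |F\cap hF|>|F|/T\}$ has at most $T|F|$ elements, and it contains $xy^{-1}$ for all but $\tau|F|^2$ pairs $x,y\in F$. Let $F'$ consist of those $x\in F$ such that $xy^{-1}\in E$ for at least two thirds of all $y\in F$. Then $|F'|\ge(1-3\tau)|F|$. For $x,x'\in F'$, there are at least $|F|/3$ ways to write
\[xx'^{-1}=(xy^{-1})(x'y^{-1})^{-1}\]
as a quotient of elements of $E$. Hence,
\[|F'F'^{-1}|\le3T^2|F|,\qquad \varepsilon':=\partial F'/|F'|=o(1).\]

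Apply Lemma~\ref{l:sym} to $F'$ with $T'=8T^2e^{n\sqrt{\varepsilon'}}$. This gives (A1), (A2) and (A4). Convolution by $\mu$ is positive semidefinite, so Jensen's inequality yields
\[\sum_g\mu^{*D}(g)\frac{|F'\cap F'g|}{|F'|}\ge(1-\varepsilon')^D\ge\frac2{T'}\]
for $D=O(n)$ and large $n$. This proves (A3).
\end{proof}

Property (A2) passes to the image of $A$ under any homomorphism $\pi$, since
\[|A^{r+2}|\ge|\pi(A)^r|\,|A^2\cap\ker\pi|\ge|\pi(A)^r|\,|A|/|\pi(A)|.\]

\section{Sums and products of short words}\label{s:sums}
\emph{In this section, $\rho$ is an absolutely irreducible representation of $\Gamma$ over a global function field, and $\rho(\Gamma)$ is not virtually solvable.}

Let $\Lambda$ be the $\bF_p$--span of $\rho(\Gamma)$. This is a prime ring, and the span of $\rho(\Omega^D)$ has dimension $O(D)$. By (F5) and Noether normalization, the center $Z$ of $\Lambda$ contains an element $z$ such that $\Lambda$ and $Z$ are free of finite rank over $\bF_p[z]$. For $W\sse\Gamma$, we let $\Sigma_m(W)$ be the set of sums of at most $m$ products of at most $m$ elements of $\rho(W)$. The results below hold for left and right modules alike.

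\begin{prop}\label{p:sums}
For all $c,\eta>0$ there exist $m$ and $\delta>0$ such that the following holds for large $n$ and $D=\lceil\delta n\rceil$. Suppose $\Omega\sse W\sse\Omega^D$ and $|\rho(W)|\ge e^{cD}$. Then every cyclic module $\Lambda x$ of order at most $p^n$ satisfies
\[|\Sigma_m(W)x|\ge p^{-\eta n}|\Lambda x|.\]
\end{prop}
\begin{proof}
Let $K_0$ be the fraction field of $Z$, and let $\OO_0$ be the integral closure of $Z$. Then $Z$ has finite index in $\OO_0$. Let $E_0$ be the divisor of poles of $z$, and put
\[Z_m=Z\cap\Sigma_m(W)\sse L(O(mD)E_0).\]
The algebra $\Lambda\otimes_Z K_0$ is central simple. So, after clearing denominators, its coordinate functionals become maps $\Lambda\to Z$ of the form $x\mapsto\sum_l a_lxb_l$ with fixed $a_l,b_l\in\Lambda$. Every fixed element of $\Lambda$ lies in some $\Sigma_m(\Omega)$. It follows that $|Z_{m_0}|\ge e^{c'D}$ for some constants $m_0$ and $c'>0$.

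\begin{claim*}
There is an $m$ such that, for large $D$ and every $W$ as above, we can find $y\in Z_m$ and $Y\sse Z_m$ with the following properties. We have $h(y)\ge D$ and $|Y|\ge p^{(1-\eta)h(y)}$, and for each $j$ the sums $\sum_{k<j}x_ky^k$ with $x_k\in Y$ are pairwise distinct.
\end{claim*}

Suppose not. Choose counterexamples with $m$ and $D$ tending to infinity, and take an ultraproduct. Let $\bK$ be the field represented by sequences in $K_0$ of height $O(D)$. We keep the notation $Z_m$ for the resulting internal subsets of $\bK$. Their union over all fixed $m$ is a ring containing $Z$. Let $\bK'$ be its fraction field.

\underline{Step 1: $[\bK:\bK']$ is finite.}
By counting, some $y_0\in Z_{m_0}$ has a pole of order at least $c''D$ at a place $v$ of $E_0$. Nonzero differences of elements of $Z_{m_0}$ have $v$--valuation $O(D)$ in absolute value. So, for a suitable fixed power $y_1$ of $y_0$, the sums $\sum_{k<j}x_ky_1^k$ with $x_k\in Z_{m_0}$ are distinct. They form a set
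\[B_j\sse\bK'\cap L(O(jD)E_0),\qquad|B_j|\ge e^{c'jD}.\]
Given $a_1,\ldots,a_k\in\bK$, the set $\sum_l a_lB_j$ has at most $e^{CjD}$ elements once the fixed number $j$ is large. Here $C$ is independent of $k$ and of the $a_l$. If $kc'>C$, then two sums coincide, and the $a_l$ are dependent over $\bK'$.

\underline{Step 2: $\bK'$ contains every sequence in $\OO_0$ of height $O(D)$.}
Choose a basis $e_1=1,e_2,\ldots,e_k$ of $\bK$ over $\bK'$. For a constant $t$, let $X$ be the internal set $L(tDE_0)$. Each $a\in X$ satisfies a relation
\[u_0a=u_1e_1+\cdots+u_ke_k,\qquad u_l\in Z_m,\quad u_0\ne0,\]
for some $m$. By countable saturation, one $m$ works for all of $X$. We have $a\in\bK'$ exactly when $u_2=\cdots=u_k=0$. Hence, $X\cap\bK'$ is internal.

By {\L}o\'s's theorem, almost all of the finite sets representing $X\cap\bK'$ are closed under addition and under those products which stay in $X$. They also contain $z$ and a fixed basis of $Z$ over $\bF_p[z]$. By induction, they contain all combinations of this basis whose coefficients have degree at most $t'D$, where $t'\to\infty$ with $t$. So, $\bK'$ contains all sequences in $Z$ of height $O(D)$. A fixed nonzero element of $Z$ multiplies $\OO_0$ into $Z$, and the step follows.

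\underline{Step 3: Construction of $y$ and $Y$.}
Put $y=f(y_0)$, where $f$ is an irreducible polynomial over $\bF_p$ of large fixed degree. Then $y$ has no zeros on $E_0$, so that $|\OO_0/y|=p^{h(y)}$. Moreover, $h(y)/D$ is bounded, and is as large as we wish. Fix $k$ with $|Z_{m_0}|^k\ge p^{h(y)}$. For independent uniform residues $a_1,\ldots,a_k$ modulo $y$, consider the map
\[(Z_{m_0})^{\times k}\to\OO_0/y,\qquad(x_l)\mapsto\sum_l a_lx_l.\]
A nonzero difference $u$ of elements of $Z_{m_0}$ satisfies $|\OO_0/u|\le p^{CD}$, with $C$ independent of $f$. So, two distinct tuples collide with probability at most $p^{CD-h(y)}$. By the Cauchy--Schwarz inequality, for some choice of the $a_l$ the image has at least
\[\tfrac12p^{h(y)-CD}\ge p^{(1-\eta)h(y)}\]
elements. Lift the $a_l$ to elements of $\OO_0$ of height $O(D)$. By Step 2, there is $g\ne0$ such that all $ga_l$ lie in some $Z_m$. Select one sum $\sum_l a_lx_l$ in each attained residue class, and multiply these sums by $g$. The resulting set $Y$ has the required properties, for one fixed $m$ and almost all members of the sequence. This contradiction proves the claim.

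The module $\Lambda x$ is annihilated by some $f\in\bF_p[z]$ of degree $n$. We have $|Z/fZ|=|\OO_0/f\OO_0|=p^{n'}$, where $n'=n[K_0:\bF_p(z)]$. Differences of the sums in the claim have height less than $jh(y)+C_mD$. So, these sums are distinct modulo $f$ when
\[j=\lfloor(n'-C_mD)/h(y)\rfloor=O(1/\delta).\]
For small $\delta$, we obtain at least $p^{(1-2\eta)n'}$ residues from some $Z_{m'}$. Finally, write $\Lambda=\sum_l Z\lambda_l$ with finitely many fixed $\lambda_l$. Then $\sum_l Z_{m'}\lambda_lx$ has density $p^{-O(\eta n)}$ in $\Lambda x$, and we rescale $\eta$.
\end{proof}

By (F6), we may take $W=\Omega^D$. With $\eta=1/2$, we obtain constants $c_1,C_1>0$ such that
\begin{equation}\label{eq:orbit}
|\Gamma x|\ge|\Lambda x|^{c_1}\qquad\text{whenever }C_1\le|\Lambda x|<\infty.
\end{equation}

\begin{lem}\label{l:submodule}
There is a $k$ with the following property. For every nonzero element $x$ of a finite $\Lambda$--module, the set of sums of at most $k$ elements of $\Gamma x$ contains a nonzero submodule.
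\end{lem}
\begin{proof}
Fix a small $\eta>0$. We may assume that $X=\Lambda x$ is large. Then $B=\Sigma_m(\Gamma)x$ has at least $|X|^{1-\eta}$ elements, for a bounded $m$. Choose a submodule $X_0$ and a coset $x_0+X_0$ maximizing
\[|B\cap(x_0+X_0)|\,/\,|X_0|^{1-2\eta}.\]
The maximum exceeds one, so $X_0\ne0$. Let $\beta$ be the law of $\gamma(b-b')$. Here $b,b'$ are uniform in $B\cap(x_0+X_0)$, the element $\gamma$ is uniform in the image of $\Gamma$ in $\operatorname{Aut}(X)$, and all three are independent. By maximality, each submodule $X_1\le X_0$ satisfies $\beta(X_1)\le[X_0:X_1]^{-1+2\eta}$.

The Fourier transform $\widehat\beta$ is nonnegative and $\Gamma$--invariant. Let $\psi$ be a nontrivial character of $X_0$, and let $Y$ be the submodule of the dual that it generates. Then
\[1+|\psi\Gamma|\,\widehat\beta(\psi)\le\sum_{\psi'\in Y}\widehat\beta(\psi')=|Y|\,\beta(Y^\perp)\le|Y|^{2\eta}.\]
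If $\eta$ is small, this implies $\widehat\beta(\psi)\le|Y|^{-c_1/2}$. Indeed, we use \eqref{eq:orbit} when $|Y|\ge C_1$, and the bound $C_1^{2\eta}-1$ otherwise.

If $|Y|=p^j$, then $\psi$ is annihilated by a monic polynomial in $z$ of degree $j$. There are at most $p^{(r+1)j}$ such characters, where $r$ is the rank of $\Lambda$ over $\bF_p[z]$. Hence, $\sum_{\psi\ne1}\widehat\beta(\psi)^l<1$ for a bounded $l$. The support of $\beta^{*l}$ is then all of $X_0$.
\end{proof}

\section{Abelian extensions}\label{s:ext}
The following proposition concerns abstract finite groups. It involves no comparison between the sizes of the kernel and the quotient.

\begin{prop}\label{p:ext}
For all $k$ and $\delta>0$ there is $\delta'>0$ with the following property. Let $Q$ be a finite quotient of $\Gamma$, and let $N$ be an abelian normal subgroup with $\gap(Q/N)\ge\delta$. Suppose that for each nontrivial character $\chi$ of $N$, the set of products of at most $k$ conjugates of $\chi$ contains a nontrivial $Q$--invariant group of characters. Then $\gap(Q)\ge\delta'$.
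\end{prop}
\begin{proof}
Assume that $\gap(Q)\to0$ along a sequence. Call a function $\varphi$ on $Q$ \emph{almost invariant} if $\EE_x|\varphi(xs)-\varphi(x)|^2=o(1)$ for all $s\in\Omega$. An almost invariant function that factors through $Q/N$ is within $o(1)$ of a constant, in mean square.

Left translations commute with right convolution. So, there is an almost invariant eigenfunction $f$ of mean square one such that $f(ax)=\chi(a)f(x)$ for all $a\in N$, where $\chi\ne1$. The function $|f|$ factors through $Q/N$, and hence is close to $1$. Dividing by it, we may assume that $|f|=1$; on cosets where $f$ vanishes, we make any equivariant choice.

Now take products of left translates of $f$. We obtain a nontrivial invariant group $X$ of characters and, for each $\chi\in X$, a function $\varphi_\chi$ such that
\[|\varphi_\chi|=1,\qquad\varphi_\chi(ax)=\chi(a)\varphi_\chi(x).\]
These functions are almost invariant, uniformly in $\chi$. After dividing by the annihilator of $X$, we may assume that $X$ is the whole dual of $N\ne1$.

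For $y\in Q$, put $\Phi_y(x)=\EE_\chi\varphi_\chi(x)\overline{\varphi_\chi(y)}$. Orthogonality of characters gives $\sum_{a\in N}|\Phi_y(ax)|^2=1$, and also
\[\EE_{x,y}\sum_{a\in N}\Phi_y(ax)|\Phi_y(ax)|^2
=\EE_{\chi,\chi'}\left|\EE_x\varphi_\chi(x)\varphi_{\chi'}(x)\overline{\varphi_{\chi\chi'}(x)}\right|^2.\]
The right side is $1-o(1)$, since each triple product factors through $Q/N$. So, for some $y$, the function $\Phi=\Phi_y$ takes a value $1-o(1)$ on all but $o(q)$ cosets of $N$, where $q=|Q/N|$.

The set $F=\{x : |\Phi(x)|>3/4\}$ meets each coset of $N$ at most once. It has $(1-o(1))q$ elements, and $\sum_x|\Phi(x)-1_F(x)|^2=o(q)$. By Parseval's identity,
\[\sum_x|\Phi(xs)-\Phi(x)|^2=q\,\EE_\chi\EE_x|\varphi_\chi(xs)-\varphi_\chi(x)|^2=o(q).\]
Therefore $|F\setminus Fs|=o(q)$ for all $s\in\Omega$.

Let $h\in Q$. On all but $o(q)$ cosets of $N$, the sets $F$ and $hF$ each have one point, and the two points differ by left multiplication by an element of $N$. This element changes along only $o(q)$ edges of the Cayley graph of $Q/N$. By expansion, it takes a single value on all but $o(q)$ cosets, uniformly in $h$.

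It follows that $|F\cap hF|$ is always $o(q)$ or $(1-o(1))q$, and that the latter case occurs for exactly one $h$ in each coset of $N$. These elements $h$ form a subgroup $H$ of order $q$. Summing $|F\cap hF|$ over $H$, we see that $F$ differs from a single coset $Hx$ in $o(q)$ elements. Then $Hxs=Hx$ for all $s\in\Omega$. So $H=Q$, which contradicts $N\ne1$.
\end{proof}

\begin{cor}\label{c:ext}
Let $\Gamma$ act on a lattice $V$ over a ring of $S$--integers in a global function field, and assume that the Zariski closure of its image has perfect identity component. For each $\delta>0$ there is $\delta'>0$ with the following property. Let $Q$ be a finite quotient of $\Gamma$, and let $N$ be a normal subgroup that embeds equivariantly in $V/\fc V$ for some ideal $\fc$. If $\gap(Q/N)\ge\delta$, then $\gap(Q)\ge\delta'$.
\end{cor}
\begin{proof}
After a finite extension of scalars, $V$ has an invariant filtration whose quotients are lattices in absolutely irreducible representations. This induces a filtration of $N$ by normal subgroups of $Q$, of bounded length. So, we may assume that the representation is absolutely irreducible.

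If the image of $\Gamma$ is virtually solvable, then it is finite, and the hypothesis of Proposition~\ref{p:ext} is immediate. Otherwise, we apply Lemma~\ref{l:submodule} to the dual of $N$.
\end{proof}

\section{Reduction to semisimple groups}
For $1\le i\le r$, let $\OO_i$ be the ring of $S_i$--integers in a global function field $K_i$ of characteristic $p$. Let $G_i$ be a smooth affine group scheme over $\OO_i$ whose generic fiber is simply connected and absolutely almost simple. We regard the $G_i$ as a single group scheme $G$ over $\OO=\prod_i\OO_i$. A \emph{prime} $P$ is a maximal ideal of $\OO$, and $\OO_P$ is the completion at $P$. A \emph{modulus} is an ideal $\fa$ of finite index, and we put $G_\fa=G(\OO/\fa)$.

\begin{defn}
A finitely generated group $\Gamma\le G(\OO)$ is \emph{standard} if it is dense in $\prod_PG(\OO_P)$, and unbounded at each place of each $S_i$.
\end{defn}

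\begin{thm}\label{t:ss}
Let $\Gamma$ be standard.
\begin{enumerate}
\item For each $M$, the numbers $\gap(G_\fa)$ are bounded away from zero over all moduli whose prime factors have multiplicity at most $M$.
\item If $p>3$, then they are bounded away from zero over all moduli.
\end{enumerate}
\end{thm}

We will prove this in the last two sections. To deduce the main results, we use Pink's theorem in the following form.

\begin{thm}[\cite{Pink}]\label{t:pink}
Let $H_1,\ldots,H_l$ be absolutely simple adjoint groups over a global function field $K$. Let $\Delta\le\prod_jH_j(K)$ be finitely generated and Zariski dense in each factor. Then there exist global fields $K_i$, absolutely simple adjoint groups $\overline G_i$ over $K_i$, a surjection $j\mapsto i(j)$, embeddings $K_{i(j)}\to K$, isogenies $(\overline G_{i(j)})_K\to H_j$, and a group $\Delta_0\le\prod_i\overline G_i(K_i)$ mapping isomorphically onto $\Delta$, with the following property. Let $S_i$ be the set of places of $K_i$ at which $\Delta_0$ is unbounded. Then the commutators of $\Delta_0$, lifted to the simply connected covers, generate a group with open closure in the product of the adelic groups away from the $S_i$.
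\end{thm}

\begin{proof}[Proof of Theorems~\ref{t:main} and~\ref{t:bounded} from Theorem~\ref{t:ss}]
In Theorem~\ref{t:main}, condition (1) passes to finite index subgroups. Finite abelian groups with boundedly many generators and a uniform gap have bounded order. So, (1) implies (2).

Suppose that $\bG^\circ$ is not perfect. Its abelianization has a finitely generated Zariski dense subgroup, whereas finitely generated unipotent groups in characteristic $p$ are finite. Hence, $\bG^\circ$ has an algebraic character with infinite image on $\Gamma\cap\bG^\circ$. Reducing it modulo large primes gives abelian congruence quotients of $\Gamma\cap\bG^\circ$ of unbounded order. So, (2) implies (3).

Now assume that $\bG^\circ$ is perfect. Passing to finite index, we assume that $\bG$ is connected. We may replace the coefficient ring by its integral closure $R'$ in a finite extension $K$ of its fraction field. This refines the congruence quotients, and keeps bounded multiplicities bounded.

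For suitable $K$, the lattice $(R')^d$ has an invariant filtration whose quotients $W_a$ are lattices in absolutely irreducible representations. Let $\Gamma_1$ be the image of $\Gamma$ in $\prod_a\GL(W_a)$. The kernel of
\[\Gamma\bmod\fa\longrightarrow\Gamma_1\bmod\fa\]
consists of block unipotent matrices. It has a normal filtration of length at most $d$, whose quotients embed equivariantly in $\bigoplus_{a,b}\Hom(W_a,W_b)/\fa$. By Corollary~\ref{c:ext}, it suffices to treat $\Gamma_1$.

The Zariski closure $H$ of $\Gamma_1$ is connected, perfect and reductive, and so is semisimple. We may assume that it is nontrivial and split over $K$. Apply Theorem~\ref{t:pink} to the image of $\Gamma_1$ in the adjoint group, and let $G_i$ be the simply connected cover of $\overline G_i$. The cokernel of $G_i(K_i)\to\overline G_i(K_i)$ is abelian of finite exponent. Hence, the preimage $\Gamma_2$ of $\Delta_0$ in $\prod_iG_i(K_i)$ maps onto a finite index subgroup of $\Delta_0$. It is finitely generated, and has compact open closure away from the $S_i$.

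The isogenies lift to a homomorphism $\phi\colon\prod_j(G_{i(j)})_K\to H$, and $\phi(\Gamma_2)$ is commensurable with $\Gamma_1$. Choose smooth affine models of the $G_i$. A principal congruence subgroup is the group of integral points of another such model, obtained by dilatation; see~\cite[Chapters 3 and 7]{BLR}. So, after passing to finite index, we may assume that $\Gamma_2$ is standard and that $\phi(\Gamma_2)\le\Gamma_1$.

The group $\Gamma_1$ is bounded at each prime of $R'$, so the places below that prime lie outside the $S_i$. The map $\phi$ is continuous at each prime, and is a morphism of integral models at all but finitely many. Therefore, each congruence quotient of $\phi(\Gamma_2)$ is a quotient of some $G_\fa$, and bounded multiplicities correspond to bounded multiplicities. Theorem~\ref{t:ss} completes the proof.
\end{proof}

\section{Square-free moduli}
\emph{For the rest of the paper, $\Gamma$ is standard.}

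Given a sequence of moduli of degree $n\to\infty$, we call a prime factor \emph{large} if its degree is at least $\frac12\log_pn$. The other primes have total degree $O(\sqrt n)$. The large prime factors satisfy $\sum_P(1+\log\deg P)=o(n)$. So, Lemma~\ref{l:regular} loses only a factor $e^{o(n)}$ when applied to bounded powers of large primes. We identify a set of primes with its product.

\begin{proof}[Proof of Theorem~\ref{t:ss} (1)]
The congruence layers of $G$ are reductions of its Lie algebra. By Corollary~\ref{c:ext}, applied at most $rM$ times, we may assume that $M=1$.

Suppose the conclusion fails. Then there are nontrivial irreducible representations with square-free conductors $\fa$ on which $\mu$ has an eigenvalue $1-o(1)$. Necessarily $n=\deg\fa\to\infty$. By (F1), their dimensions are at least $e^{cn}$. Let $A\sse G_\fa$ be given by Proposition~\ref{p:approx}.

\begin{claim*}
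Every set $\PP$ of large prime factors of $\fa$ has a subset $I$ such that $A^3$ projects onto $G_I$ and $|A\bmod\PP|\le e^{o(n)}|G_I|$.
\end{claim*}

Choose a regular subset $B$ of $A\bmod\PP$ by Lemma~\ref{l:regular}, with branching numbers $N_P$. Let $X$ and $Y$ be independent and uniform in $B$. For $s\in\Omega^2$, the element $XsY^{-1}$ lies in $A^4$. By (A2) and the chain rule for the Shannon entropy $\mathrm H$,
\[\sum_{P\in\PP}\left(\mathrm H(X_PsY_P^{-1}\mid X_{<P},Y_{<P})-\log N_P\right)=o(n).\]
Each term is nonnegative. So, there are numbers $\kappa_P\ge1$ with $\sum_P\kappa_P=o(n)$, and for each $P$ two fibers $U,V$ of $B$ at $P$, such that
\[\sum_{s\in\Omega^2}\left(\mathrm H(usv^{-1})-\log N_P\right)\le\kappa_P\]
for independent uniform $u\in U$ and $v\in V$.

No value of $usv^{-1}$ has probability above $1/N_P$. Let $E_s$ be the set of values with probability at least $e^{-10\kappa_P}/N_P$. By Markov's inequality, with probability at least $9/10$ we have $usv^{-1}\in E_s$ for all $s$. Let $U'$ consist of those $u$ for which this happens for at least two thirds of all $v$. Then $|U'|\ge N_P/2$. From the identity $usu'^{-1}=(usv^{-1})(u'v^{-1})^{-1}$, we see that
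\[|U'sU'^{-1}|\le3e^{20\kappa_P}N_P\qquad(s\in\Omega^2).\]

Put $F=U'\Omega$. Then $|FF^{-1}|\le e^{O(\kappa_P)}|F|$, and $|F\cap Fs|\ge|F|/|\Omega|$ for $s\in\Omega$. Lemma~\ref{l:sym} yields a subset of $G_P$ containing $\Omega$, whose size is within a factor $e^{O(\kappa_P)}$ of $N_P$, and whose tripling is $e^{O(\kappa_P)}$. This set generates $G_P$, so (F2) gives
\[\min\{\log N_P,\ \log(|G_P|/N_P)\}=O(\kappa_P).\]
Let $I$ be as in Lemma~\ref{l:regular}. For $P\notin I$, we have $\log N_P=O(\log(|G_P|/N_P))$ by (F1). Hence, $\sum_{P\notin I}\log N_P=o(n)$, and the claim follows.

Apply the claim to the set $\PP$ of all large prime factors. By (A2) and (A4), the set $J=\PP\setminus I$ has degree $\gg n$. For some $i$, the part of $J$ belonging to $\OO_i$ has degree $\gg n$. If $D$ is a small constant multiple of $n$, then the image of $\Omega^D$ in $G_i(\OO_i)$ injects modulo that part. By (A3) and (F6), we have $\log|A\bmod J|\gg n$. A second application of the claim gives $J'\sse J$ of degree $\gg n$ such that $A^3$ projects onto $G_{J'}$.

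Choose a section $\psi\colon G_I\to A^3$. For independent uniform $x,y\in G_I$, consider the elements
\[\psi(x)\psi(y)\psi(xy)^{-1},\qquad s\,\psi(y)\psi(sy)^{-1}\quad(s\in\Omega).\]
They lie in $A^9$ and are trivial modulo $I$. For each $P\in J'$, at least one of them is noncentral modulo $P$ with probability at least $1/100$. Indeed, otherwise (F4) gives a homomorphism from $G_I$ to $G_P/Z(G_P)$ that agrees with $\psi$ on $98\%$ of $G_I$. This homomorphism then sends $s\bmod I$ to the class of $s\bmod P$ for each $s\in\Omega$. That is impossible, since $\Omega$ generates $G_I\times G_P$.

By averaging, some $u\in A^9$ is trivial modulo $I$ and noncentral on a subset of $J'$ of degree $\gg n$. A noncentral conjugacy class in $G_P$ has at least $m(G_P)$ elements. So, $u$ has at least $e^{c'n}$ conjugates by elements of $A^3$, all trivial modulo $I$. It follows that
\[|A^{18}\bmod\PP|\ge e^{c'n}|G_I|,\]
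contradicting the claim and (A2).
\end{proof}

\section{General moduli}
\emph{We now assume that $p>3$.} Let $\fg=\bigoplus_i\fg_i$ be the Lie algebra of $G$, let $\fz$ be its center, and put $\overline\fg=\fg/\fz$. Over $K_i$, the module $\overline\fg_i$ is absolutely irreducible, the group acts trivially on the center, and $[\fg_i,\fg_i]=\fg_i$; see~\cite{Hog}.

Let $\Gamma(\fb)$ be the kernel of reduction modulo $\fb$. When $\fc$ divides $\fb$, smoothness gives equivariant isomorphisms
\[\Gamma(\fb)/\Gamma(\fb\fc)\cong\fg\otimes\fb/\fb\fc\cong\fg/\fc\fg.\]
Under the first one, group commutators induce Lie brackets.

\begin{lem}\label{l:order}
The $\bF_p$--span $\Lambda$ of $\Gamma$ has finite index in $\End_\OO(\overline\fg)$.
\end{lem}
\begin{proof}
By (F5), the semiprime ring $\Lambda$ is finite over $\bF_p[z]$ for some $z\in\OO$. Since $\Gamma$ is unbounded at the places of the $S_i$, the element $z$ has a pole at each of them. So, $\OO$ is finite over $\bF_p[z]$. It suffices to show that $\Gamma$ spans $\End_K(\overline\fg\otimes K)$ over $F=\bF_p(z)$, where $K=\prod_iK_i$.

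The Weil restriction $\operatorname{Res}_{K/F}G$ is smooth and connected, and $\Gamma$ has open closure in its points over a completion of $F$. Hence, $\Gamma$ is Zariski dense in it. We may therefore compute the $\overline F$--span of $G(K\otimes_F\overline F)$ instead. The ring $K\otimes_F\overline F$ is a product of rings $B=\overline F[\epsilon]/(\epsilon^q)$, over each of which $G$ is split.

By irreducibility, the span of $G(B)$ is a full matrix algebra over some $\overline F$--subalgebra of $B$. If $q>1$, this subalgebra has an element with nonzero linear term, because $\fg$ acts nontrivially on $\overline\fg$. So, the subalgebra is $B$. Finally, the elements $g-1$ with $g\in G(B)$ generate the unit ideal in their own factor, and vanish in the other factors. The span is thus the whole product.
\end{proof}

\begin{lem}\label{l:dim}
There is $c>0$ such that every irreducible representation of $G_\fa$ with conductor $\fa$ has dimension at least $c\,e^{c\deg\fa}$.
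\end{lem}
\begin{proof}
The representation is a tensor product over the primes. By (F1), we may assume that all multiplicities $e_P$ are at least two. Put $\fc=\prod_PP^{\lfloor e_P/2\rfloor}$, so that $\deg\fc\ge\frac13\deg\fa$. The restriction to $\Gamma(\fa\fc^{-1})/\Gamma(\fa)$ contains the orbit of a character $\chi\in\fg^*/\fc\fg^*$. Since the conductor is $\fa$, the annihilator of $\chi$ is $\fc$.

The lattice $\fg^*$ has no nonzero invariants. So, the kernel of $\xi\mapsto((s-1)\xi)_{s\in\Omega}$ on $\fg^*/\fc\fg^*$ is annihilated by a fixed modulus. For some $s$, the annihilator of $\chi'=(s-1)\chi$ therefore has degree at least $\deg\fc/|\Omega|-O(1)$. Note that $\chi'\in\overline\fg^*/\fc\overline\fg^*$. By Lemma~\ref{l:order}, its component in some $\overline\fg_i^*$ generates a module of order at least $c'e^{c'\deg\fa}$. We conclude from \eqref{eq:orbit} and the inequality $|\Gamma\chi'|\le|\Gamma\chi|^2$.
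\end{proof}

In particular, for all but finitely many $P$, we have $\log m(G_{P^e})\gg\deg P$ uniformly in $e$, and $G(\OO_P)$ is topologically perfect.

\begin{lem}\label{l:deep}
Let $n\to\infty$, and let $A\sse\Gamma$ be symmetric sets satisfying {\rm(A1)} and {\rm(A3)}. Fix $\alpha\in(0,1)$. Let $\fa$ be moduli of degree at most $n$ whose multiplicities $e_P$ all exceed $1/\alpha$. Then for some $C=C(\alpha)$ and all large $n$,
\[|A^C\bmod\fa|\ge e^{-O(\alpha n)}|G_\fa|,\]
where the implied constant does not depend on $\alpha$.
\end{lem}
\begin{proof}
Put $\fb_0=\prod_PP^{\lceil\alpha e_P\rceil}$, which has degree at most $2\alpha n$. Let $D$ be a large constant multiple of $\alpha n$, and let $x,y$ be independent with law $\mu^{*D}$. With probability at least $e^{-o(n)}/|G_{\fb_0}|$, both lie in $A$ and they are congruent modulo $\fb_0$. By (F6), this exceeds the probability that $x^{-1}y$ is central in some factor $G_i$. So, there is an element
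\[w\in A^2\cap\Gamma(\fb_0)\]
of length $O(\alpha n)$ which is noncentral in each factor.

For $P$ dividing $\fa$, let $b_P$ be the largest integer such that $[w,s]\equiv1\bmod P^{b_P}$ for all $s\in\Omega$. Put $\fb=\prod_PP^{b_P}$. Then $\fb_0$ divides $\fb$, and comparing heights gives $\deg\fb=O(\alpha n)$. Let $X_s$ be the class of $[w,s]$ in $\overline\fg\otimes\fb/\fb^2$.

\begin{claim*}
The $\Lambda$--module generated by the $X_s$ has bounded index in $\overline\fg\otimes\fb/\fb^2$.
\end{claim*}

Suppose that all $X_s$ are divisible by $P^t$, where $t\le b_P$. The map $\gamma\mapsto[w,\gamma]$ defines a cocycle on $G(\OO_P)$ with values in $\fg\otimes P^{b_P}/P^{b_P+t}$. Its values come from $\fz$, so it is a homomorphism. Thus $[w,\gamma]\equiv1\bmod P^{b_P+t}$ for all $\gamma$ in the closed commutator subgroup of $G(\OO_P)$.

For all but finitely many $P$, this forces $t=0$. For each remaining $P$, the commutator subgroup is Zariski dense. The matrix entries of $[w,\gamma]-1$ lie in a fixed finite dimensional space of regular functions of $\gamma$. On this space, the supremum norms over $G(\OO_P)$ and over its commutator subgroup are equivalent. So, $t$ is bounded. The claim now follows from Lemma~\ref{l:order}.

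Let $\eta>0$. By Lemma~\ref{l:order}, there are fixed elements of $\Lambda$ that act as a nonzero scalar on one $\overline\fg_i$ and as zero on the others. Apply these to the $X_s$. To each resulting vector, apply Proposition~\ref{p:sums} with $W=A\cap\Omega^{\lceil\delta n\rceil}$; its hypothesis holds by (A3) and (F6). Sums of translates of the $X_s$ are represented by products of conjugates of the $[w,s]$. So, for some $C$, the image of $A^C\cap\Gamma(\fb)$ has density at least $e^{-\eta n}$ in $\overline\fg\otimes\fb/\fb^2$.

Conjugating the $[w,s]$ by a fixed finite set of words, we obtain a bounded number of classes $X_1,\ldots,X_l$ that generate an $\OO$--submodule of bounded index. Since $[\fg,\fg]$ has finite index in $\fg$, the additive map
\[\left(\overline\fg\otimes\fb^j/\fb^{j+1}\right)^{\oplus l}\to\fg\otimes\fb^{j+1}/\fb^{j+2},\qquad(Y_k)\mapsto\sum_k[X_k,Y_k]\]
has a cokernel of bounded order. By induction, for each $j\ge2$ there is $C_j$ such that the image of $A^{C_j}\cap\Gamma(\fb^j)$ has density at least $\exp(-(2l)^j\eta n)$ in $\Gamma(\fb^j)/\Gamma(\fb^{j+1})$.

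Put $J=\lceil1/\alpha\rceil$, and choose $\eta$ with $J(2l)^J\eta\le\alpha$. Multiplying the layers, we see that a bounded power of $A$ has density at least
\[e^{-\alpha n}/|G_{\fb^2}|=e^{-O(\alpha n)}\]
in $G_{\fb^J}$. The modulus $\fa$ divides $\fb^J$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:ss} (2)]
Suppose the conclusion fails. By Lemma~\ref{l:dim} and Proposition~\ref{p:approx}, there are moduli $\fa$ of degree $n\to\infty$ and sets $A\sse G_\fa$ satisfying (A1)--(A4).

Fix a small $\eta>0$. Pass to a subsequence. By the pigeonhole principle, there is $M=\eta^{-j}$ with $0\le j\le1/\eta$ such that the primes with multiplicity in $(M,M/\eta]$ contribute at most $\eta n$ to the degree of $\fa$. Put $\alpha=\eta/M$. Let $\fa_1$ be the part of $\fa$ supported on the large primes of multiplicity at most $M$. Let $\fa_2$ be the part supported on the primes of multiplicity greater than $1/\alpha$, and define $\fb_0$ from $\fa_2$ as in the proof of Lemma~\ref{l:deep}.

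By Part (1), the walk on $G_{\fa_1}$ is pointwise within a factor two of uniform after $O_M(n)$ steps. So, (A3) implies that $A$ has density $e^{-o(n)}$ modulo $\fa_1$. Let $B$ be the set of elements of $A^2$ that are trivial modulo $\fb_0$. Then $B$ has density $e^{-O(\alpha n)}$ modulo $\fa_1$.

Apply Lemma~\ref{l:regular} to the groups $G_{P^{e_P}}$, where $P$ divides $\fa_1$. Since $\log m(G_{P^e})\gg\deg P$, the primes that are discarded have total degree $O(\alpha n)$. Hence, $B^3$ projects onto $G_{\fa_1'}$ for a divisor $\fa_1'$ of $\fa_1$ with
\[\deg\fa_1'\ge\deg\fa_1-O(M\alpha n)=\deg\fa_1-O(\eta n).\]

By Frobenius's character formula, every element of a finite group $H$ is a product of $g$ commutators as soon as $m(H)^{2g}>|H|$. Applying this to each factor, we see that every element of $G_{\fa_1'}$ is a product of $g=O(M)$ commutators. Put $B_1=B^3$, and let $B_{j+1}$ be the set of products of $g$ commutators $[x,y]$ with $x\in B_1$ and $y\in B_j$. Each $B_j$ projects onto $G_{\fa_1'}$ and is trivial modulo $\fb_0^j$. For $j=\lceil1/\alpha\rceil$, it is trivial modulo $\fa_2$.

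We combine this with Lemma~\ref{l:deep}, applied to $\fa_2$ and the preimage of $A$ in $\Gamma$. For some $C=C(\eta)$, we obtain
\[|A^C|\ge e^{-O(\alpha n)}|G_{\fa_1'}||G_{\fa_2}|\ge e^{-O(\eta n)}|G_\fa|.\]
The implied constant does not depend on $\eta$. For small $\eta$, this contradicts (A2) and (A4).
\end{proof}

\end{document}
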